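\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Bowl}{\mathrm{Bowl}}
\newcommand{\wy}{\langle y\rangle}
\newcommand{\eps}{\varepsilon}

\title{On a conjecture of White and Wang}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
White and Wang conjectured that translating blowup limits of mean convex mean curvature flows are rotationally symmetric. We prove this in all dimensions, at all singular times and without 2-convexity, for every blowup sequence whose scaling factors are at most $\exp(d^{-\gamma})$, where $d$ is the distance from the base point to the singular point. We also show that the conjecture is false for complete noncompact flows in $\RR^{n+1}$, $n\geq 3$, even for convex ones. In $\RR^4$, a single such flow has every noncollapsed translator as a type II blowup limit.
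\end{abstract}

\maketitle

\section{Introduction}

Let $\MM=\{M_t\}$ be a mean curvature flow of hypersurfaces in $\RR^{n+1}$. Given space-time points $X_j=(x_j,t_j)$ and factors $\lambda_j\to\infty$, any subsequential limit of the flows
\begin{equation}\label{eq_blowup}
M^j_t=\lambda_j\big(M_{t_j+\lambda_j^{-2}t}-x_j\big)
\end{equation}
is called a \emph{blowup limit}. Fixed base points produce shrinking solitons. Moving base points can also produce \emph{translating solitons}, i.e. solutions of $H=\langle V,\nu\rangle$. The basic examples are the rotationally symmetric bowl, denoted by $\Bowl^n\subset\RR^{n+1}$, and the products $\RR^{j}\times\Bowl^{n-j}$.

\begin{conj}[White \cite{White_nature}, Wang \cite{Wang}, see {\cite[Conj. 1.1]{Has}}]\label{conjecture}
Up to a Euclidean factor, every translating blowup limit of a mean convex flow is rotationally symmetric.
\end{conj}

Wang \cite{Wang} proved this for $n=2$, and Haslhofer \cite{Has} proved it for 2-convex flows in all dimensions. Both showed that the bowl is the only translator in the relevant class. Beyond the 2-convex case that strategy cannot work, since for $n\geq3$ there are strictly convex noncollapsed translators without rotational symmetry \cite{Wang,HIMW}. Following \cite{BC,ADS,CHH} and many other works, Bamler-Lai \cite{BL1,BL2} classified all ancient asymptotically cylindrical flows. Up to Euclidean factors, these are spheres, bowls, ancient ovals, and the translators from \cite{HIMW}. What remains is to decide which members of this list are blowup limits of a single flow. For Wang's translators, this question is raised in \cite{Has}.\\

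Our first theorem rules out the nonsymmetric translators, and also the ovals, unless the rescaling is exponentially fast. We denote the parabolic distance by $d$.

\begin{theo}\label{main_thm}
For every $n\geq 2$ there exists $\gamma>0$ with the following property. Let $\MM$ be a unit-regular integral Brakke flow in $\RR^{n+1}$ that has the multiplicity one cylinder $\RR^k\times S^{n-k}$, $1\leq k\leq n-1$, as a tangent flow at $X_0$. Suppose that $X_j\to X_0$, $\lambda_j\to\infty$, and
\begin{equation}\label{eq_rate}
\lambda_j\leq \exp\big(d(X_j,X_0)^{-\gamma}\big).
\end{equation}
Then every limit of the flows \eqref{eq_blowup} is either empty, a static plane, a round shrinking $\RR^k\times S^{n-k}$, or a translating $\RR^{k-1}\times\Bowl^{n-k+1}$.
\end{theo}

The singularity may be degenerate and need not be isolated. All singularities of the flow of a closed embedded mean convex hypersurface are cylindrical or spherical \cite{White_nature,HK}, and no translators occur at spherical ones. Hence Conjecture \ref{conjecture} holds for these flows along all sequences satisfying \eqref{eq_rate}.

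The restriction on the sequence can be traded for a very weak curvature bound. Let $r(X)$ be the regularity scale, i.e. the supremum of all $r$ such that the flow is smooth with curvature at most $1/r$ in the parabolic ball $P(X,r)$.

\begin{coro}\label{main_cor}
If $r(X)\geq\exp(-d(X,X_0)^{-\gamma})$ for all points $X\neq X_0$ of the flow near $X_0$, then the conclusion of Theorem \ref{main_thm} holds for all blowup limits at $X_0$. In particular, this is the case if $1/r$ is bounded by some power of $1/d$.
\end{coro}

Our second theorem concerns complete flows with bounded curvature. As usual in this setting, the base points need not stay in a compact set. Let $\{W_q\}_{q\geq 0}$ be the family of translators whose tangent flow at $-\infty$ is $\RR^2\times S^{n-2}$, see Theorem \ref{thm_BL}. Here $W_0=\RR\times\Bowl^{n-1}$, while for $q>0$ the translator $W_q$ is strictly convex and not rotationally symmetric.

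\begin{theo}\label{thm_example}
For every $n\geq3$ there is a smooth mean curvature flow $\{M_t\}_{t\in[0,T_*)}$ of complete convex hypersurfaces in $\RR^{n+1}$, with $T_*<\infty$, which is noncollapsed, uniformly 3-convex, and has bounded curvature on compact time intervals, such that the following holds. There are points $o_t\in M_t$ with $(T_*-t)H(o_t)^2\to\infty$, and the blowup limits with $X_j=(o_{t_j},t_j)$, $\lambda_j=H(o_{t_j})$, $t_j\to T_*$, are exactly $\Bowl^n$ and all the $W_q$, $q\geq0$.
\end{theo}

So for complete flows Conjecture \ref{conjecture} fails in the first case not covered by \cite{Has}. For $n=3$ the list consists of all noncollapsed translators, which by \cite{BLL} include Wang's examples.\\

Let us compare with earlier work. The expansion of the flow at a cylindrical singularity was studied by Sun-Xue \cite{SX}, Sun-Wang-Xue \cite{SWX} and Bamler-Lai \cite{BL1}. These papers are the closest to Theorem \ref{main_thm}. Our additional task is to follow the flow around \emph{nearby} base points, down to scales exponentially smaller than their distance from $X_0$. For the singularities of generic flows see \cite{Sze,DHS}, and for the relation between ovals and accumulating spherical singularities see \cite{CHH_note}. Complete rotationally symmetric flows with type II singularities modelled on the bowl were constructed by Isenberg-Wu \cite{IW}.

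Several of our tools are borrowed. The cubic weight in Section \ref{sec_step} comes from Bricmont-Kupiainen \cite{BK}, and the alternation of extension and improvement from Colding-Minicozzi \cite{CM} and \cite{BL1}. The Riccati equation for the quadratic mode appears in \cite{FL,DH_hearing,SX,BL1}, and the invariant cones in Section \ref{sec_decay} are a discrete version of the lemma of Merle-Zaag \cite{MZ}. Creating oscillation by modifying the initial data further and further out is familiar from Pol\'a\v{c}ik-Yanagida \cite{PY}.\\

Here is an outline of the proof of Theorem \ref{main_thm}. Near a cylinder, the quadratic part of the renormalized flow is a symmetric matrix that approximately solves $\dot A=-A^2$. Ovals and nonsymmetric translators are produced by negative eigenvalues, and an eigenvalue $-a$ needs renormalized time $1/a$ to become large. We therefore want to show that $a\leq d^{\gamma}$ at distance $d$ from $X_0$. In Section \ref{sec_step} we derive the Riccati equation. It is far too inaccurate for this purpose, since positive eigenvalues cause errors that are powers of $1/|\log d|$. To get around this, in Section \ref{sec_lin} we consider the translation functions $\langle e,\nu\rangle$, which solve a linear equation and can be followed up to exponentially small errors. In Section \ref{sec_decay} we prove that at $X_0$ they decay exponentially for all $e$ in a certain subspace $E$, and that the remaining directions carry positive eigenvalues. In Section \ref{sec_blowup} we move the base point. Both properties persist for renormalized time $d^{-\gamma}$, so the flow can leave the cylinder only through an unstable mode, which yields a bowl or a cylinder. Theorem \ref{thm_example} is proved in Section \ref{sec_example} by a Baire category argument.

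\begin{rema}[What remains open]
We do not settle Conjecture \ref{conjecture} for closed flows along sequences violating \eqref{eq_rate}, and Theorem \ref{thm_example} uses noncompactness in an essential way. A closed counterexample would have to violate the curvature bound in Corollary \ref{main_cor}. In view of the arbitrary singular sets that Tsiamis \cite{Tsi} constructed in nearly Euclidean metrics, we expect that excluding one would require the analyticity of the equation.
\end{rema}

\section{Preliminaries}\label{sec_prelim}

The renormalized flow centered at $X=(x,t)$ is $\bar M^X_\tau=e^{\tau/2}(M_{t-e^{-\tau}}-x)$. We use the following parts of the classification.

\begin{theo}[{Bamler-Lai \cite{BL1}, \cite[Thm. 1.2, 1.3, 1.6]{BL2}}]\label{thm_BL}
Let $\NN$ be an ancient unit-regular integral Brakke flow whose tangent flow at $-\infty$ is $\RR^k\times S^{n-k}$ with multiplicity one.
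\begin{enumerate}
\item[(a)] $\NN$ is convex, and smooth until it becomes extinct. It is a translator, or the product of a compact flow with a Euclidean factor.
\item[(b)] If the renormalized flow converges to the cylinder exponentially fast as $\tau\to-\infty$, then $\NN$ is a round shrinking cylinder or $\RR^{k-1}\times\Bowl^{n-k+1}$.
\item[(c)] Normalize translators by fixing the axis of the cylinder, the unit velocity and the tip. For $k=1$ the only one is $\Bowl^n$. For $k=2$ they form a family $\{W_q\}$, parametrized homeomorphically by $q\in[0,\infty)$. We have $W_0=\RR\times\Bowl^{n-1}$, and $W_q$ does not split off a line for $q>0$.
\end{enumerate}
\end{theo}

Part (b) is the case where the invariant $\mathsf Q$ of \cite{BL1,BL2} vanishes; see also \cite{CH}.\\

Set $m=n-k$. Given an orthonormal frame, we write points as $(y,z)\in\RR^k\times\RR^{m+1}$. The \emph{graph} of a function $v$ on a subset of $\RR^k\times S^m$ consists of the points $(y,\sqrt{2m}\,(1+v(y,\omega))\,\omega)$. For graphs, the renormalized flow reads
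\begin{equation}\label{eq_v}
\partial_\tau v=Lv+Q(v),\qquad L=\Delta_y-\tfrac12 y\cdot\nabla_y+\tfrac1{2m}\Delta_\omega+1.
\end{equation}
Write $|v|_l=\sum_{i\leq l}|\nabla^iv|$, which is a pointwise quantity, and $\wy=(1+|y|^2)^{1/2}$. The term $Q$ is a smooth function of $(v,\nabla v,\nabla^2v)$, affine in $\nabla^2v$ and independent of $y$, with
\begin{equation}\label{eq_Q}
Q(v)=-\tfrac12v^2-\tfrac1m v\Delta_\omega v-\tfrac1{2m}|\nabla_\omega v|^2+O(|v|_2^3).
\end{equation}
If $\sigma$ denotes the elapsed time, the substitution $y=e^{\sigma/2}\xi$ removes the drift from \eqref{eq_v} and turns $\Delta_y$ into $e^{-\sigma}\Delta_\xi$. Schauder estimates will always be applied on unit balls after such a substitution.

We need the following standard form of pseudolocality. It follows by compactness from \cite[Thm. 1.5]{INS}, local regularity \cite{White_reg}, and uniqueness for the flow starting at the cylinder.
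\begin{itemize}
\item[(P)] Given $T<\infty$ and $\eps>0$ there is $\eta>0$ as follows. Suppose that $R\geq1/\eta$, and that in $\{|y|,|z|\leq R\}$ the slice $\bar M_\tau$ consists of regular points and is a graph with $|v|_4\leq\eta$. Then for $\sigma\in[0,T]$, in $\{|y|,|z|\leq e^{\sigma/2}R/2\}$ the slice $\bar M_{\tau+\sigma}$ consists of regular points and is a graph with $|v|_3\leq\eps$.
\end{itemize}

The operator $L$ is selfadjoint in $L^2(e^{-|y|^2/4})$. The product of a Hermite polynomial of degree $i$ and a spherical harmonic of degree $l$ has eigenvalue $1-\frac i2-\frac{l(l+m-1)}{2m}$. The unstable space $\HH_+$ is spanned by $1$, with eigenvalue $1$, and by the $y_i$ and $\omega_\alpha$, with eigenvalue $\frac12$. The kernel $\HH_0$ is spanned by the rotation modes $y_i\omega_\alpha$ and by the functions
\[
p_A=\tfrac14\big(\langle Ay,y\rangle-2\operatorname{tr}A\big),\qquad A\in\RR^{k\times k}\text{ symmetric}.
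\]
Let $\Pi_+$ and $\Pi$ be the orthogonal projections to $\HH_+$ and $\HH_+\oplus\HH_0$. On these spaces we use the $L^2$-norm, and $|A|$ is the operator norm. Computing Gaussian moments gives
\begin{equation}\label{eq_moments}
\Pi(p_A^2)=2p_{A^2}+\mathrm{const},\qquad \Pi_+\big(p_A\,\alpha\cdot y\big)=(A\alpha)\cdot y .
\end{equation}

\begin{lemm}\label{lemma_semigroup}
There is $C=C(n)$ such that the following holds.
\begin{enumerate}
\item[(a)] If $|q|\leq\wy^3$, then $|e^{\sigma L}q|\leq Ce^{\sigma}\wy^3$ and $|e^{\sigma L}(1-\Pi)q|\leq Ce^{-\sigma/(2m)}\wy^3$.
\item[(b)] If $\sigma\geq5$, then $|e^{\sigma(L-1/2)}(1-\Pi_+)q|\leq Ce^{-\sigma/2}\|q\|_{L^2}\,e^{|y|^2/100}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $P_\sigma$ be the semigroup generated by $\Delta_y-\frac12y\cdot\nabla_y$. Then $P_\sigma h(y)$ is the Gaussian average of $h$ with center $e^{-\sigma/2}y$ and variance $2(1-e^{-\sigma})$. If $|h|\leq\wy^3$, this gives $|P_\sigma h|\leq C\wy^3$, and for $\sigma\geq1$ and $i\leq 3$ it gives
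\[
|\nabla^iP_\sigma h|\leq Ce^{-i\sigma/2}\langle e^{-\sigma/2}y\rangle^3.
\]
If $h$ is orthogonal to all polynomials of degree less than $i$, it follows that $|P_\sigma h|\leq Ce^{-i\sigma/2}\wy^3$. Indeed, for $|y|\geq e^{\sigma/2}$ we use the undifferentiated bound. For $|y|\leq e^{\sigma/2}$ we use Taylor's formula at $0$, noting that by orthogonality the Taylor polynomial is bounded by the $L^2$-norm of the remainder. We apply this with $i=3$ and $i=2$ to the components of $(1-\Pi)q$ of spherical degree $0$ and $1$. On the remaining component, the semigroup of $\frac1{2m}\Delta_\omega+1$ decays like $e^{-\sigma/m}$. This proves (a).

For (b), use the spectral gap until time $\sigma-5$. Then use the bound $|P_5h(y)|\leq C\|h\|_{L^2}\exp(e^{-5}|y|^2/4)$, which follows from the Cauchy-Schwarz inequality, and the smoothing on $S^m$.
\end{proof}

\section{Weighted estimate for the graph function}\label{sec_step}

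We will choose a large step length $T$, then a small $\delta>0$, and then a small $\bar U>0$, all depending only on $n$. In this section and the next, $C$ depends only on $n$, and $C_T$ only on $n$ and $T$. For $U>0$ we set
\[
R=R(U)=\delta U^{-1/2}.
\]

\begin{defi}\label{def_control}
Let $b\in\HH_+$, let $A$ be symmetric, and suppose $|b|,|A|\leq U$. A slice of a renormalized flow is \emph{$(U,b,A)$-controlled} in a given frame, if in $\{|y|,|z|\leq R\}$ it consists of regular points and is the graph of $v=b+p_A+w$, where
\[
|w|_4\leq U^{3/2}\wy^3,\qquad |\Pi(1_{\{|y|\leq R\}}w)|\leq U^{5/2}.
\]
\end{defi}

\begin{prop}\label{prop_step}
There is $C_1=C_1(n,T,\delta)$ such that the following holds. Let $\bar M_\tau$ be $(U,b,A)$-controlled, with $U\leq\bar U$. Then $\bar M_{\tau+T}$ is $(U',b',A')$-controlled in a frame within $C_1U^2$ of the old one, where
\begin{equation}\label{eq_step}
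|b'-e^{TL}b|\leq C_1U^2,\qquad |A'-A+TA^2|\leq C_1\big(U|b|+U^{5/2}\big),
\end{equation}
and
\begin{equation}\label{eq_U}
U'=\max\big\{U-\tfrac T2U^2,\,|b'|,\,|A'|\big\}\in[U/2,2e^TU].
\end{equation}
The same holds for $\mu\bar M_{\tau+T}+x$ in place of $\bar M_{\tau+T}$, provided $|\mu-1|+|x|\leq U^3$.
\end{prop}

\begin{proof}
Write $p=b+p_A$, and let $\sigma\in[0,T]$ be the elapsed time.

\emph{Step 1: A rough bound.} Initially $|v|_4\leq CU\wy^2\leq C\delta^2$. For small $\delta$, property (P) shows that $v$ extends to $\{|\xi|\leq R/2\}$ with $|v|_3\leq\eps$. We regard \eqref{eq_v} as a linear equation for $v$, which in the variables $(\xi,\omega,\sigma)$ is uniformly parabolic with bounded H\"older coefficients. By the maximum principle,
\[
|v|\leq e^{C_T\sigma}\big(CU\langle\xi\rangle^2+e^{\langle\xi\rangle-R/2}\big).
\]
For $|\xi|\leq\frac25R$ the second term in the bracket is less than $U$, if $\bar U$ is small. Schauder estimates therefore give
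\begin{equation}\label{eq_rough}
|v|_2\leq C_TU\wy^2\qquad\text{for }|\xi|\leq \tfrac38 R.
\end{equation}
The same bound holds for the local H\"older norms of $\nabla^2v$ and, when $\sigma\geq1$, for $|v|_{10}$.

\emph{Step 2: The remainder improves.} Let $\chi$ be a fixed cutoff function of $\xi/R$, with $\chi=1$ for $|\xi|\leq R/4$ and $\chi=0$ for $|\xi|\geq R/3$. Set
\[
q=\chi\,(v-e^{\sigma L}p),\qquad F=(\partial_\sigma-L)q.
\]
Since $\partial_\sigma\chi+\frac12y\cdot\nabla\chi=0$, the function $F-\chi Q(v)$ is bounded by $C_TR^{-1}U\wy^2$. It is supported where $U\wy^2\geq\delta^2/16$, and we may assume $R^{-1}\leq\delta^2$. Hence
\begin{equation}\label{eq_F}
|F|\leq C_TU^2\wy^4\,1_{\{|\xi|\leq R/3\}}\leq C_T\delta\, U^{3/2}\wy^3 .
\end{equation}
Moreover, $|q(0)|\leq U^{3/2}\wy^3$ and $|\Pi q(0)|\leq2U^{5/2}$. By Duhamel's formula and Lemma \ref{lemma_semigroup},
\[
|q|\leq\big(Ce^{-\sigma/(2m)}+C_T\delta\big)U^{3/2}\wy^3.
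\]
Schauder estimates give $|q|_2\leq C_TU^{3/2}\wy^3$ on $[0,T]$. On $[T-1,T]$, the interior estimates for $\partial_\sigma-L$ hold with constants independent of $T$. Choosing $T$ large and then $\delta$ small, we thus obtain
\begin{equation}\label{eq_improved}
\chi=1\quad\text{and}\quad|q|_5\leq\tfrac1{10}U^{3/2}\wy^3\qquad\text{for }\sigma=T,\ |y|\leq3R.
\end{equation}

\emph{Step 3: The low modes.} From now on, implied constants may depend on $T$ and $\delta$. Where $\chi=1$ we have $|v-p_A|_2=O((|b|+U^{3/2})\wy^3)$. Elsewhere we have $U^2=O(U^{5/2}\wy)$. So \eqref{eq_Q} and \eqref{eq_F} imply
\[
F=-\tfrac12p_A^2+O\big((U|b|+U^{5/2})\wy^6\big)
\]
everywhere. Define $b'$, $A'$ and a rotation mode $\varrho$ by
\[
b'+p_{A'}+\varrho=e^{TL}p+\Pi q(T)=e^{TL}\big(p+\Pi q(0)\big)+\int_0^Te^{(T-\sigma)L}\,\Pi F\,d\sigma .
\]
Using \eqref{eq_moments} we get \eqref{eq_step} and $\varrho=O(U^2)$.

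\emph{Step 4: The new frame.} Rotate the frame by the rotation of size $O(U^2)$ that corresponds to $\varrho$. This changes the coordinates $(y,\omega)$ of a point of the graph by $O(U^2\wy)$. As $|v|_5=O(U\wy^2)$, the new graph function satisfies
\[
|v'-(v-\varrho)|_4=O(U^3\wy^3)\qquad\text{for }|y|\leq2R.
\]
A dilation and a translation of size $U^3$ cause an error of the same form. Thus $w'=v'-b'-p_{A'}$ equals $(1-\Pi)q(T)$ up to such an error. By \eqref{eq_improved} we have $|w'|_4\leq\frac15U^{3/2}\wy^3$. Since Gaussian tails beyond the radius $R'=R(U')$ are smaller than any power of $U$, we also have $\Pi(1_{\{|y|\leq R'\}}w')=O(U^3)$. As $U'\geq U/2$ and $R'\leq\sqrt2R$, this proves the proposition.
\end{proof}

\section{Weighted estimate for the translation functions}\label{sec_lin}

Fix a unit vector $e\in\RR^{n+1}$, with components $(e_y,e_z)$ in the current frame. On a graph we consider
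\begin{equation}\label{eq_phi}
\phi=\frac{\langle e,\nu\rangle}{\langle\omega,\nu\rangle}=e_z\cdot\omega-\sqrt{2m}\;e_y\cdot\nabla_yv-\frac{e_z\cdot\nabla_\omega v}{1+v}.
\end{equation}
Translating the flow by $\eps e$ translates the renormalized flow by $\eps e^{\tau/2}e$. Hence $e^{\tau/2}\phi$ solves the linearization of \eqref{eq_v}, that is
\begin{equation}\label{eq_lin}
\partial_\tau\phi=(L-\tfrac12)\phi+DQ(v)\phi .
\end{equation}
On a controlled slice we decompose
\[
\phi=c+\ell+\psi,\qquad c+\ell=\Pi_+(1_{\{|y|\leq R\}}\phi),
\]
where $c$ is constant and $\ell=\alpha\cdot y+\beta\cdot\omega$. We set $\|\psi\|=\sup_{|y|\leq R}e^{-|y|^2/16}|\psi|_3$ and
\[
N^+=|c|,\qquad N^0=|\ell|,\qquad N^-=\|\psi\|+e^{-R^2/64},\qquad N=N^++N^0+N^- .
\]
The point of the next estimate is that all errors are proportional to $N$, which may be exponentially small in $1/U$.

\begin{prop}\label{prop_lin}
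In the situation of Proposition \ref{prop_step}, there is $C_2=C_2(n,T,\delta)$ such that the decomposition on the new slice satisfies
\begin{equation}\label{eq_lin1}
|c'-e^{T/2}c|+|\ell'-\ell|\leq C_2UN,\qquad\|\psi'\|\leq\tfrac12\|\psi\|+C_2UN.
\end{equation}
If $|b|\leq U^{3/2}$, then moreover
\begin{equation}\label{eq_lin2}
|\ell'|\geq(1-T|A|)\,|\ell|-C_2U^{3/2}N-C_2UN^- .
\end{equation}
\end{prop}

\begin{proof}
Let $h(\sigma)=(11+5e^{-\sigma})^{-1}$, so that $h'=5e^{-\sigma}h^2$. If the constant $\eps$ in (P) is small, then $CN\exp(C_T\sigma+h(\sigma)|\xi|^2)$ is a supersolution of \eqref{eq_lin} on $\{|\xi|\leq R/2\}$. It dominates $|\phi|$ at $\sigma=0$. It also does so at $|\xi|=R/2$, because $|\phi|\leq C$ and $N\geq e^{-R^2/64}$. The maximum principle and Schauder estimates give
\[
|\phi|_2\leq C_TNe^{|\xi|^2/10}\qquad\text{for }|\xi|\leq\tfrac38R,
\]
with the same bound for local H\"older norms and, when $\sigma\geq1$, for $|\phi|_8$.

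With $\chi$ as before, set $q=\chi\,(\phi-e^{\sigma/2}c-\ell)$ and $F=(\partial_\sigma-L+\frac12)q$. Where $\chi\neq1$ we have $e^{|\xi|^2/10}\leq U^2e^{|\xi|^2/9}$. Together with \eqref{eq_rough} this yields
\[
|F-\chi DQ(v)\phi|\leq C_TU^2Ne^{|\xi|^2/9},\qquad|F|\leq C_TUNe^{|\xi|^2/9}.
\]
Also, $q(0)=\chi\psi$ and $|\Pi_+q(0)|\leq U^2N$.

In the variable $\xi$, the linear evolution is a heat flow of total duration at most $1$, which maps $e^{|\xi|^2/9}$ to a function bounded by $Ce^{|\xi|^2/5}$. By Duhamel's formula and Schauder estimates,
\begin{equation}\label{eq_q1}
|q|_2\leq C_T\big(\|\psi\|+UN\big)e^{2|\xi|^2/9}\qquad\text{on }[0,T].
\end{equation}
For $\sigma\geq T-1$ we have $|\xi|^2/5\leq|y|^2/100$, and we can estimate the contribution of $q(0)$ by Lemma \ref{lemma_semigroup}(b). Interior estimates then give
\begin{equation}\label{eq_q2}
|q(T)|_4\leq\big(Ce^{-T/2}\|\psi\|+C_TUN\big)e^{|y|^2/50}\qquad\text{for }|y|\leq3R.
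\end{equation}
Furthermore,
\begin{equation}\label{eq_q3}
\Pi_+q(T)=\int_0^Te^{(T-\sigma)(L-1/2)}\,\Pi_+F\,d\sigma+O(U^2N)=O(UN).
\end{equation}

The change of frame, the dilation and the translation do not affect $\langle e,\nu\rangle$. They change the coordinates $(y,\omega)$ and the factor $\langle\omega,\nu\rangle$ by $O(U^2\wy)$ in $C^3$. By \eqref{eq_q2}, which has one derivative and some Gaussian weight to spare, they change $\phi$ by $O(U^2N)$ in the norm $\|\cdot\|$. Truncating at $|y|=R'$ changes the projection by $O(U^2N)$. So for large $T$, the estimates \eqref{eq_q2} and \eqref{eq_q3} imply \eqref{eq_lin1}.

Now assume $|b|\leq U^{3/2}$. The derivative at $p_A$ of the quadratic part of \eqref{eq_Q} is $-p_A(1+\frac1m\Delta_\omega)$, which annihilates $\beta\cdot\omega$. Using $|v-p_A|_2=O(U^{3/2}\wy^3)$ and \eqref{eq_q1}, we obtain
\[
F=-p_A\big(e^{\sigma/2}c+\alpha\cdot y\big)+O\Big(\big(U^{3/2}N+U\|\psi\|\big)\wy^4e^{2|y|^2/9}\Big).
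\]
Since $\frac29<\frac14$, the error is integrable against polynomials times $e^{-|y|^2/4}$. By \eqref{eq_q3} and \eqref{eq_moments},
\[
\ell'=\ell-T(A\alpha)\cdot y+O\big(U^{3/2}N+U\|\psi\|\big),
\]
which implies \eqref{eq_lin2}.
\end{proof}

\section{Decay estimate at the singular point}\label{sec_decay}

The constants $T$ and $\delta$ are now fixed, with $e^{T/2}\geq5$. From here on $C$ may depend on them, but not on $\bar U$, which we will decrease finitely many more times.

Starting from a controlled slice, we iterate Proposition \ref{prop_step} for as long as $U_i\leq\bar U$, and obtain a sequence $(U_i,b_i,A_i)$. We call the index $i$ \emph{neutral} if $|b_i|\leq C_1U_i^2$, and \emph{good} if it is neutral and $A_i\geq-U_i/2$.

\begin{lemm}\label{lemma_iteration}
The following holds along the iteration.
\begin{enumerate}
\item[(a)] If $i$ is not neutral, then $|b_{i+1}|\geq4|b_i|$ and $i+1$ is not neutral.
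\item[(b)] If $i$ is neutral, then each of the ordered eigenvalues $a_i$ of $A_i$ satisfies
\begin{equation}\label{eq_riccati}
|a_{i+1}-a_i+Ta_i^2|\leq CU_i^{5/2},
\end{equation}
and $U_{i+1}=\max\{U_i-\frac T2U_i^2,-a^{\min}_{i+1}\}$. If $i$ is good, then $U_{i+1}=U_i-\frac T2U_i^2$.
\item[(c)] If $i$ is neutral, then for every unit vector $e$,
\begin{equation}\label{eq_link}
N_i^++N_i^-+\big|\ell_i-e_z\cdot\omega+\sqrt{m/2}\,(A_ie_y)\cdot y\big|\leq CU_i^{3/2}.
\end{equation}
\item[(d)] If $U_i>\bar U$, so that the iteration stops at $i$, then on $\{|y|\leq1\}$ the graph function $v_i$ differs by more than $\bar U^{3/2}$ from the graph function of any rotation of the cylinder.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) The first claim follows from \eqref{eq_step}. Next, either $U_{i+1}=|b_{i+1}|$ or $U_{i+1}\leq2U_i$. In both cases $|b_{i+1}|>C_1U_{i+1}^2$.

(b) Since $a\mapsto a-Ta^2$ is increasing on $[-U_i,U_i]$, inequality \eqref{eq_riccati} follows from \eqref{eq_step} and the min-max principle. In particular, all eigenvalues of $A_{i+1}$ are at most $U_i-\frac T2U_i^2$. As $|b_{i+1}|\leq CU_i^2$, the claims about $U_{i+1}$ follow from \eqref{eq_U}.

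(c) Insert $|v_i-p_{A_i}|_4\leq CU_i^{3/2}\wy^3$ into \eqref{eq_phi}.

(d) Otherwise, on $\{|y|\leq1\}$ we have $v_i=\varrho+O(U_i^{3/2})$ for some rotation mode $\varrho=O(U_i)$. Hence $b_i+p_{A_i}-\varrho=O(U_i^{3/2})$, and by linear independence $|b_i|+|A_i|\leq CU_i^{3/2}$. This is impossible for small $\bar U$, since $\max\{|b_i|,|A_i|\}=U_i\leq 2e^T\bar U$.
\end{proof}

If $i$ is good, then $R_{i+1}^2\geq R_i^2+\delta^2T/2$. So by \eqref{eq_lin1} there is $\vartheta=\vartheta(n)<1$ such that
\begin{equation}\label{eq_MZ}
N^+_{i+1}\geq4N^+_i-CU_iN_i,\qquad|N^0_{i+1}-N^0_i|\leq CU_iN_i,\qquad N^-_{i+1}\leq\vartheta N^-_i+CU_iN_i .
\end{equation}
In particular, for good $i$ we have
\begin{equation}\label{eq_cone}
N_i^+\geq N^0_i+N^-_i\quad\Longrightarrow\quad N^+_{i+1}\geq\max\big\{2N^+_i,\;N^0_{i+1}+N^-_{i+1}\big\}.
\end{equation}

Now let $\MM$ and $X_0$ be as in Theorem \ref{main_thm}. By uniqueness of cylindrical tangent flows \cite{CM}, the slices $\bar M^{X_0}_\tau$ converge locally smoothly to a cylinder. So if $\tau_0$ is large, then $\bar M^{X_0}_{\tau_0}$ is $(\bar U,0,0)$-controlled, and by Lemma \ref{lemma_iteration}(d) the iteration starting from this slice never stops. Write $\tau_i=\tau_0+iT$.

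\begin{prop}\label{prop_decay}
For this iteration all indices are good, and $\tau_iU_i\to2$. There are $\kappa=\kappa(n)>0$, an integer $l\in\{0,\ldots,k\}$, and an $l$-dimensional subspace $E\subset\RR^{n+1}$ with the following properties.
\begin{enumerate}
\item[(a)] The largest $k-l$ eigenvalues of $A_i$ satisfy $\tau_ia_i\to1$.
\item[(b)] For all large $i$ and all unit vectors $e\in E$ we have $N_i\leq e^{-\kappa\tau_i}$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $b_i$ is bounded, all indices are neutral by Lemma \ref{lemma_iteration}(a). Suppose that $a_i^{\min}<-U_i/2$ for some $i$. Then Lemma \ref{lemma_iteration}(b) gives $a^{\min}_{i+1}\leq a^{\min}_i-\frac T2(a^{\min}_i)^2$ and $a^{\min}_{i+1}<-U_{i+1}/2$. By induction $a_i^{\min}\to-\infty$, which is absurd. So all indices are good, $U_{i+1}=U_i-\frac T2U_i^2$, and therefore $\tau_iU_i\to2$.

For each ordered eigenvalue, $\mu_i=\tau_ia_i$ is bounded, and by \eqref{eq_riccati}
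\begin{equation}\label{eq_mu}
\mu_{i+1}=\mu_i+\frac{T}{\tau_i}\Big(\mu_i-\mu_i^2+O(\tau_i^{-1/2})\Big).
\end{equation}
Suppose that $|\mu_i|\geq C'\tau_i^{-1/2}$ for some large $i$, where $C'$ is a large constant. From then on, $|\mu_i|$ grows by a factor of at least $1+\frac{T}{4\tau_i}$ in each step, as long as $\mu_i\leq\frac12$. For negative $\mu_i$ this contradicts boundedness. For positive $\mu_i$ the sequence reaches $\frac12$, and then \eqref{eq_mu} forces $\mu_i\to1$. Thus, for some $l$, the largest $k-l$ eigenvalues satisfy (a) and the other $l$ eigenvalues are $O(\tau_i^{-3/2})$.

Let $E_i\subset\RR^{n+1}$ be the subspace of the $i$-th axis spanned by the eigenvectors for these $l$ eigenvalues, and let $E$ be a subsequential limit of the $E_i$. By \eqref{eq_link},
\begin{equation}\label{eq_upper}
N^0_i(e)\leq C\tau_i^{-3/2}\qquad\text{for all unit vectors }e\in E_i .
\end{equation}
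Since $N_i^+$ is bounded, \eqref{eq_cone} shows that $N^+_i<N^0_i+N^-_i$ for all $i$ and all unit vectors $e$.

We claim that there is an index $i_*$, independent of $e$, such that for $i_*\leq i\leq j$,
\begin{equation}\label{eq_lower}
N^-_i\leq N^0_i\quad\Longrightarrow\quad N^0_j\geq C^{-1}(\tau_i/\tau_j)^{6/5}N^0_i .
\end{equation}
To see this, let $\zeta_j=N^-_j/N^0_j$. If $\zeta_j\leq1$, then $N_j\leq4N^0_j$, and \eqref{eq_MZ} gives $\zeta_{j+1}\leq\vartheta\zeta_j+CU_j\leq1$. Hence $\zeta_j\leq1$ for all $j\geq i$, and $\sum_{j\geq i}U_j\zeta_j\leq C$. For large $j$ we have $|A_j|\leq\frac{11}{10}\tau_j^{-1}$, so \eqref{eq_lin2} gives
\[
N^0_{j+1}\geq\Big(1-\frac{11\,T}{10\,\tau_j}-CU_j^{3/2}-CU_j\zeta_j\Big)N^0_j .
\]
The last two terms are summable, and \eqref{eq_lower} follows.

Now let $e\in E$ be a unit vector, and suppose that $N^-_i(e)<N^0_i(e)$ for some $i\geq i_*$. Along the subsequence, choose unit vectors $e_j\in E_j$ with $e_j\to e$. For large $j$ we have $N^-_i(e_j)<N^0_i(e_j)$. By \eqref{eq_lower}, the numbers $\tau_j^{6/5}N^0_j(e_j)$ are bounded away from zero, contradicting \eqref{eq_upper}.

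Therefore $N^0_i\leq N^-_i$, and hence $N_i\leq4N_i^-$, for all unit vectors in $E$ and all $i\geq i_*$. Then $N^-_{i+1}\leq(\vartheta+CU_i)N^-_i$ by \eqref{eq_MZ}, which proves (b).
\end{proof}

\section{Blowup analysis}\label{sec_blowup}

Let $X$ be a point with $d=d(X,X_0)>0$ small, and let $i_0$ be the first index with $\tau_{i_0}\geq|\log d|$. Consider the time slice of $\MM$ that corresponds to $\bar M^{X_0}_{\tau_{i_0}}$. In the renormalized flow centered at $X$ it appears at time $\tau_{i_0}+O(d)$, as
\[
\mu\bar M^{X_0}_{\tau_{i_0}}+x,\qquad|\mu-1|+|x|\leq Cd^{1/2}\leq U_{i_0-1}^3 .
\]
By the last sentence of Proposition \ref{prop_step}, we may thus change the center from $X_0$ to $X$ in the step from $i_0-1$ to $i_0$, and then continue the iteration along $\bar M^X$. In this section, $(U_i,b_i,A_i)$ and $N_i$ refer to this modified iteration. For $i\geq i_0$, the index $i$ corresponds to the renormalized time $\tau_i+O(d)$.

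\begin{prop}\label{prop_persist}
There is $\gamma=\gamma(n)>0$ such that the following holds if $d$ is small enough. If $\tau_i\leq3d^{-\gamma}$ and all indices up to $i$ are neutral, then all of them are good.
\end{prop}

\begin{proof}
We argue by induction, so assume that $i\geq i_0$ and that all indices $j<i$ are good. Then for $j\leq i$ the numbers $U_j$ are the same as in Proposition \ref{prop_decay}, and \eqref{eq_MZ}, \eqref{eq_cone} and \eqref{eq_mu} hold for the steps $i_0-1\leq j<i$. By \eqref{eq_mu}, the inequality $\mu_j\geq\frac12$ is preserved. Hence the largest $k-l$ eigenvalues of $A_i$ are at least $1/(2\tau_i)$.

Let $e\in E$ be a unit vector, and write $S_j=N^0_j+N^-_j$. Proposition \ref{prop_decay} gives $S_{i_0-1}\leq Cd^{\kappa}$. Let $i_1$ be the first index in $[i_0-1,i]$ with $N^+_{i_1}\geq S_{i_1}$, and let $i_1=i$ if there is none. For $i_0-1\leq j<i_1$ we have $S_{j+1}\leq(1+C/\tau_j)S_j$, and thus
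\[
S_{i_1}\leq C\tau_i^{C_3}d^\kappa
\]
for some $C_3=C_3(n)$. We set $\gamma=\kappa/(C_3+2)$, so that $S_{i_1}\leq C\tau_i^{-2}$.

For $i_1\leq j<i$, the implication \eqref{eq_cone} gives $N_j\leq2N_j^+\leq2^{j-i+1}N_i^+$. Moreover, $N^+_i\leq CU_i^{3/2}$ by \eqref{eq_link}. Summing $S_{j+1}\leq S_j+CU_jN_j$ over these $j$, we obtain $S_i\leq CU_i^{3/2}$.

Using \eqref{eq_link} again, we conclude that
\[
|e_z|+|A_ie_y|\leq CU_i^{3/2}\qquad\text{for all unit vectors }e\in E.
\]
So the projection of $E$ to the axis is $l$-dimensional, and $A_i$ has at least $l$ eigenvalues of modulus at most $CU_i^{3/2}$. For small $d$, none of them is among the $k-l$ eigenvalues found above. This accounts for all eigenvalues, and hence $A_i\geq-CU_i^{3/2}\geq-U_i/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
We may assume $d_j=d(X_j,X_0)>0$, since otherwise the limit is the tangent flow. We run the modified iteration with $X=X_j$, and pass to subsequences freely. Let $\sigma_j=2\log\lambda_j$. By \eqref{eq_rate} we have $\sigma_j\leq2d_j^{-\gamma}$.\\

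\noindent\underline{Case 1:} Suppose that all indices with $\tau_i\leq3d_j^{-\gamma}$ are neutral. By Proposition \ref{prop_persist} they are good, so $U_i\leq C/\tau_i$. For $\tau_i$ at bounded distance from $\sigma_j$, both $U_i$ and the changes of frame therefore tend to zero. For $i<i_0$ the control refers to the center $X_0$, but there the two renormalizations differ by $O(d_j^{1/2})$. Together with \eqref{eq_rough}, this shows that the flows \eqref{eq_blowup} converge to a round shrinking $\RR^k\times S^{n-k}$.\\

\noindent\underline{Case 2:} Suppose that there is a first index $I=I(j)$ that is not neutral, and that $\tau_I\leq3d_j^{-\gamma}$. Then $I\geq i_0$, and Proposition \ref{prop_persist} gives $U_i\leq C/\tau_i$ for $i\leq I$. In particular, $U_I\to0$ as $j\to\infty$. By Lemma \ref{lemma_iteration}(a), from $I$ onwards $|b_i|$ grows by a factor of at least $4$ in each step. So the iteration stops at some index $J=J(j)$, where $\bar U<U_J\leq2e^T\bar U$. For $I\leq i<J$ we have
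\[
|A_{i+1}|\leq|A_i|+CU_i^2\leq|A_i|+C|b_i|.
\]
Summing this and using \eqref{eq_U}, we get
\begin{equation}\label{eq_exit}
U_i\leq U_I+C\,4^{i-J}\qquad\text{for }I\leq i\leq J .
\end{equation}

Rescale $\MM$ around $X_j$ by the factors $e^{\tau_J/2}$, and pass to a limit $\NN$. It is an ancient unit-regular integral Brakke flow. By \eqref{eq_exit} and the bound for $i\leq I$, for each integer $s\geq0$ its renormalized slice at time $-sT$ is a limit of controlled slices with $U\leq C4^{-s}$, and consecutive frames differ by at most $C16^{-s}$. Using \eqref{eq_rough} at intermediate times, we see that the renormalized flow of $\NN$ converges exponentially fast to a fixed cylinder as $\tau\to-\infty$. By Theorem \ref{thm_BL}(b), the flow $\NN$ is a round shrinking $\RR^k\times S^{n-k}$ or $\RR^{k-1}\times\Bowl^{n-k+1}$. By Lemma \ref{lemma_iteration}(d), it is not a cylinder that is singular at the space-time origin. So the origin is a regular point of $\NN$, or lies outside its support.

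It remains to compare the two scales. If $\sigma_j-\tau_J\to-\infty$, then by \eqref{eq_exit} we can argue as in Case 1. If $\sigma_j-\tau_J$ stays bounded, the limit of \eqref{eq_blowup} is a rescaling of $\NN$. If $\sigma_j-\tau_J\to+\infty$, then the limit is a static plane or empty, since by local regularity \cite{White_reg} the convergence to $\NN$ is smooth near the origin. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main_cor}]
By \cite[Thm. 1.12]{BL2}, a blowup limit at $X_0$ that is neither empty nor a plane is one of the flows in Theorem \ref{thm_BL}. It thus has a regular point with nonzero curvature. Let $X_j'\to X_0$ be corresponding points of $\MM$. By local regularity, $r(X_j')$ is comparable to $\lambda_j^{-1}$. The sequence $(X_j',r(X_j')^{-1})$ satisfies \eqref{eq_rate}, and has the same limit up to translation and scaling.
\end{proof}

\section{Complete convex counterexamples}\label{sec_example}

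In this section $n\geq3$, and we use coordinates $(s,y,z)\in\RR\times\RR\times\RR^{n-1}$. Our initial data are tubes around planar convex sets. Fix a radial mollifier $\eta$ supported in $B_{1/2}\subset\RR^2$. For a nonempty closed convex set $P\subset\RR^2$, let
\[
K^P=\{\Psi\leq1\},\qquad\Psi(s,y,z)=\big(\eta*\operatorname{dist}(\cdot,P)^2\big)(s,y)+|z|^2 .
\]
We have $0\leq\nabla^2\Psi\leq2$, and all higher derivatives are uniformly bounded. Every point of $K^P$ lies within distance $1$ of $P\times\{0\}$, where $\Psi\leq\frac14$. Hence $\frac34\leq|\nabla\Psi|\leq2$ on $\partial K^P$. It follows that all principal curvatures lie in $[0,\frac83]$, and that at least $n-2$ of them are at least $1$. By Blaschke's rolling theorem, $\partial K^P$ is noncollapsed and uniformly 3-convex, with constants depending only on $n$.

For compact $P$, these properties and convexity are preserved by the flow \cite{Andrews,HK}. For general $P$, let $K^P_t$ be the increasing limit of the flows of $K^{P\cap\bar B_i}$, and let $T_P$ be the limit of their extinction times. We will use the following consequence of the interior estimates of Ecker-Huisken \cite{EH}. If one of our convex flows contains a ball of radius $\rho$ at time $t$, then within distance $D$ of that ball it is locally a uniformly Lipschitz graph on $[0,t]$. There its curvature and all derivatives are bounded in terms of $\rho$ and $D$. In particular, $\partial K^P_t$ is a smooth convex flow for $t<T_P$, noncollapsed and uniformly 3-convex with the same constants. The construction is monotone in $P$ and commutes with translations.

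\begin{lemm}\label{lemma_continuity}
If $P_j\to P$ in the local Hausdorff sense, then $\liminf T_{P_j}\geq T_P$, and the flows converge locally smoothly on $[0,T_P)$.
\end{lemm}

\begin{proof}
We may assume $0\in P$. Given $i$ and $\eps>0$, for large $j$ we have $(1-\eps)K^{P\cap\bar B_i}\subset K^{P_j}$. By comparison, $\liminf T_{P_j}\geq T_P$, and a subsequence converges locally smoothly on $[0,T_P)$ to a convex flow $K_t'\supset K^P_t$ with $K'_0=K^P$. The set $(1-\eps)K'_0$ has positive distance from $\partial K^P$. By the avoidance principle for noncompact flows \cite{White_avoid}, we get $(1-\eps)K'_{t/(1-\eps)^2}\subset K^P_t$ for $t<(1-\eps)^2T_P$. Letting $\eps\to0$ gives $K'_t=K^P_t$.
\end{proof}

Let $\mathcal P$ be the space of closed convex sets $P\subset\{s\geq0\}$ that are symmetric under $y\mapsto-y$ and contain the ray $[0,\infty)\times\{0\}$. With the local Hausdorff topology it is compact and metrizable. We call $\sup_P|y|$ the \emph{width} of $P$.

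For $P\in\mathcal P$, the set $K_t^P$ is $\mathbb{Z}_2\times O(n-1)$-symmetric and lies in $\{s\geq-1\}$. Translations in the positive $s$-direction map it into itself. So $\partial K^P_t$ meets the $s$-axis in a single point $o_t$. We set
\[
\Sigma_P(t)=H(o_t)\,\big(\partial K^P_t-o_t\big).
\]
All translators below are normalized to have velocity $\partial_s$ and tip at the origin. For $W_q$, the axis of the cylinder is the $(s,y)$-plane.

\begin{lemm}\label{lemma_tips}
Let $P\in\mathcal P$. The flow has bounded curvature on compact subintervals of $[0,T_P)$, and $H(o_t)\to\infty$ as $t\to T_P$. For any $t_j\to T_P$, the flows rescaled by $H(o_{t_j})$ around $(o_{t_j},t_j)$ subconverge to $\Bowl^n$ or to some $W_q$. Moreover:
\begin{enumerate}
\item[(a)] If $P$ has finite width, then $\Sigma_P(t)\to\Bowl^n$ as $t\to T_P$.
\item[(b)] If $P$ has infinite width, then $T_P=T_*:=\frac1{2(n-2)}$ and $(T_*-t)H(o_t)^2\to\infty$.
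\item[(c)] If $P$ contains a sector $\{|y|\leq\eps s\}$ with $\eps>0$, then $\Sigma_P(t)\to W_0$ as $t\to T_P$.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose first that the width is finite. As $s\to\infty$, the translates $P-(s,0)$ increase to a strip. The flow associated with this strip is $\RR\times C_t$, where $C_t\subset\RR^n$ is a compact convex flow. By monotonicity and Lemma \ref{lemma_continuity}, the flow $C_t$ becomes extinct at time $T_P$, and $K_t^P$ is contained in $\RR\times C_t$ and smoothly asymptotic to it. This gives the curvature bound, and shows that the inradius of $K^P_t$ tends to zero.

Suppose next that the width is infinite. The flow associated with $\RR^2$ is a round cylinder, so
\begin{equation}\label{eq_contained}
K^P_t\subset\big\{|z|^2\leq2(n-2)(T_*-t)\big\}.
\end{equation}
Given $t<T_*$, Lemma \ref{lemma_continuity} provides $D<\infty$ such that the flow associated with a disc of radius $D$ still contains a ball around its center at time $t$. The cross-sections of $P$ are intervals that increase with $s$ and have unbounded length. So each point of $P$ lies within a uniformly bounded distance of a disc of radius $D$ contained in $P$. This yields $T_P=T_*$ and the curvature bound. By \eqref{eq_contained}, the inradius again tends to zero.

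In both cases, noncollapsing implies $H(o_t)\to\infty$. By \cite[Thm. 1.12, 1.14]{HK}, the rescaled flows subconverge to an ancient, convex, noncollapsed, uniformly 3-convex flow with $H(0,0)=1$. Its tangent flow at $-\infty$ is $\RR^k\times S^{n-k}$ with $k\leq2$. At time zero it bounds a region that contains the positive $s$-axis and lies in $\{s\geq0\}$. Such a region is not the product of a compact set and a Euclidean factor. By Theorem \ref{thm_BL} and the symmetry, the limit is $\Bowl^n$ or some $W_q$, normalized as above.

In case (a), the set $K^P_t$ contains no line, so it is strictly convex for $t>0$ by the strong maximum principle. Since it is asymptotic to $\RR\times C_t$ with $C_t$ strictly convex, it is uniformly 2-convex at any fixed positive time. The maximum principle, which applies as the curvature is bounded, preserves the 2-convexity constant. All limits are therefore uniformly 2-convex, and equal $\Bowl^n$ by \cite[Thm. 1.2]{Has}.

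In case (b), if $(T_*-t_j)H(o_{t_j})^2$ were bounded, then by \eqref{eq_contained} the limit would lie in $\{|z|\leq C\}$. But each of our translators encloses arbitrarily large balls.

In case (c), translations by vectors in the sector map $P$ into itself, and hence map $K^P_t$ into itself. So every limit encloses a two-dimensional cone. By Du-Haslhofer \cite{DH_blowdown}, if an ancient noncollapsed uniformly 3-convex flow does not split off a line, then the blowdown of its time slices is at most one-dimensional. Thus every limit splits off a line, and equals $W_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_example}]
Fix a metric for locally smooth convergence of convex hypersurfaces. For $\Sigma\in\{\Bowl^n,W_0\}$ and $j\in\mathbb N$, consider
\[
\mathcal U_j(\Sigma)=\big\{P\in\mathcal P:\ H(o_t)>j\text{ and }\operatorname{dist}(\Sigma_P(t),\Sigma)<1/j\text{ for some }t<T_P\big\}.
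\]
These sets are open by Lemma \ref{lemma_continuity}. Every $P\in\mathcal P$ is the limit of the sets $P\cap\{|y|\leq D\}$ as $D\to\infty$, and also of the sets $P+\{|y|\leq\eps s\}$ as $\eps\to0$. Hence they are dense by Lemma \ref{lemma_tips}(a) and (c). The set of all $P$ of width greater than $j$ is open and dense as well. By Baire's theorem, there is a $P\in\mathcal P$ of infinite width that lies in all the $\mathcal U_j(\Sigma)$. Set $M_t=\partial K^P_t$.

Let $\Omega$ be the set of subsequential limits of $\Sigma_P(t)$ as $t\to T_*$. By Lemma \ref{lemma_tips}, it only remains to show that $\Omega$ is all of $\{\Bowl^n\}\cup\{W_q\}_{q\geq0}$. Since the curvature is bounded on compact time intervals, the times provided by $\mathcal U_j(\Sigma)$ tend to $T_*$. So $\Omega$ contains $\Bowl^n$ and $W_0$. As the limit set of a continuous precompact path, $\Omega$ is connected. If it missed some $W_q$ with $q>0$, then $\Omega\cap\{W_{q'}:q'<q\}$ would be a nonempty proper subset of $\Omega$ that is both open and closed. This is impossible, and the theorem follows.
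\end{proof}

\end{document}
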